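\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}

\begin{document}

\title{Weyl asymptotics for the resonances of non-radial scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.} In odd dimensions we prove a Weyl law for the resonances of every real bounded potential supported in a ball which is continuous and non-zero at the boundary. No symmetry or genericity is assumed. We obtain a similar result for inhomogeneous acoustic media.

\section{Introduction and statement of results}

Let $B$ be the open unit ball in ${\bf R}^d$, $d\ge 3$ odd, and put $\Gamma=\partial B$. Consider the operator
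$$P=-n(x)^{-1}\Delta+V(x),$$
where $n$ and $V$ are bounded and real-valued, $\inf n>0$, and $n=1$, $V=0$ outside $B$. It is self-adjoint on $L^2({\bf R}^d,n\,dx)$ with domain $H^2({\bf R}^d)$. The resolvent $(P-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ extends meromorphically from $\Im\lambda\gg1$ to ${\bf C}$, and its poles are the resonances. Let $N(r)$ be the number of resonances with $|\lambda|\le r$, and let $N(r;\theta_1,\theta_2)$ be the number of those which also satisfy $\theta_1\le\arg(-\lambda)\le\theta_2$. Multiplicities are always counted.

The bound $N(r)=O(r^d)$ is classical (\cite{Z2}, \cite{SZ}, \cite{V1}). It is an old problem to find the asymptotics of $N(r)$ for a given scatterer without spherical symmetry (see the survey \cite{Z4} and the introductions of \cite{C4}, \cite{DV}). We solve it under a condition imposed only at $\Gamma$. We say that a bounded function $q$ on $B$ has {\it boundary profile} $v\in C(\Gamma)$ {\it of order} $\alpha\ge0$ if
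\begin{equation}
\lim_{\delta\to0}\ \operatorname*{ess\,sup}_{1-\delta<|x|<1}\left|(1-|x|)^{-\alpha}q(x)-v(x/|x|)\right|=0.\tag{1.1}
\end{equation}
For $\Re k>0$ and $\nu\ge0$ set, with the principal branches,
\begin{equation}
\rho(k,\nu)=\sqrt{\nu^2+k^2},\qquad \psi(k,\nu)=\rho+\nu\log\frac{k}{\nu+\rho},\tag{1.2}
\end{equation}
\begin{equation}
{\cal H}(k)=\frac{4}{(d-2)!}\int_0^\infty\max\{\Re\psi(k,\nu),0\}\,\nu^{d-2}d\nu.\tag{1.3}
\end{equation}
The function ${\cal H}$ is homogeneous of degree $d$. We put
$$h_d(\theta)={\cal H}(-ie^{i\theta}),\quad 0<\theta<\pi,\qquad c_d=\frac{d}{2\pi}\int_0^\pi h_d(\theta)d\theta .$$
These are the function and the constant which occur in the upper bounds of \cite{St}. The main result of the paper is

\begin{Theorem}
Let $n\equiv1$ and let $V$ have a nowhere vanishing boundary profile of some order $\alpha\ge0$. Then
\begin{equation}
N(r)=c_dr^d+o(r^d),\quad r\to\infty.\tag{1.4}
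\end{equation}
Moreover, for all $0<\theta_1<\theta_2<\pi$,
\begin{equation}
N(r;\theta_1,\theta_2)=\frac{r^d}{2\pi d}\int_{\theta_1}^{\theta_2}\left(h_d''(\theta)+d^2h_d(\theta)\right)d\theta+o(r^d).\tag{1.5}
\end{equation}
\end{Theorem}

In particular, (1.4) holds for every real $V\in C(\overline B)$ without zeros on $\Gamma$. These potentials form an open subset of $C(\overline B;{\bf R})$. For a ball of radius $R$ one replaces $r$ by $Rr$ in the right-hand sides.

\medskip\noindent
{\bf Remark 1.} Zworski \cite{Z1} proved (1.4) for radial $V\in C^2(\overline B)$ with $V|_\Gamma\neq0$. The constant was identified in \cite{St}, and the distribution in sectors was found in \cite{C4}. The known asymptotics for non-radial potentials are generic. Following the results of \cite{C2}, \cite{CH}, \cite{C4} on the growth of $N(r)$, Dinh and Vu \cite{DV} obtained (1.4), with a remainder estimate, outside a pluripolar subset of suitable holomorphic families. Cunningham \cite{Cu} has recently shown that generic potentials have maximal resonance density in all dimensions, and Sj\"ostrand \cite{Sj} has proved a semi-classical Weyl law for randomly perturbed potentials. These results do not decide whether a prescribed non-radial potential is exceptional. Theorem 1.1 says that there are no exceptions among the potentials it covers. As far as we know, it is the first Weyl law for $N(r)$ valid on an open set of potentials in dimension $d\ge3$.

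\medskip
In the acoustic case the interior of the scatterer contributes to the leading term. Let $\omega_d$ be the volume of $B$ and set
$$\tau=\frac{\omega_d}{(2\pi)^d}\int_B\left(n(x)^{d/2}-1\right)dx.$$

\begin{Theorem}
Let $V\equiv0$ and $n|_B\in C^\infty(\overline B)$. Assume either that
\begin{equation}
n-1\ \text{has a nowhere vanishing boundary profile of order }\alpha\ge1,\tag{1.6}
\end{equation}
or that the limit of $n$ from inside satisfies
\begin{equation}
n|_\Gamma\equiv n_0,\quad n_0\neq1\ \text{a constant}.\tag{1.7}
\end{equation}
Then $N(r)=(c_d+2\tau)r^d+o(r^d)$, and (1.5) holds.
\end{Theorem}

\noindent
{\bf Remark 2.} When $n$ is constant in $B$ the asymptotics of $N(r)$ are due to Stefanov \cite{St}. In Theorem 1.2 the index is arbitrary away from $\Gamma$, and nothing is assumed about trapped rays.

\medskip
We also locate the resonances. Put ${\cal L}=\{\ell+\frac{d-2}{2}:\ell=0,1,\dots\}$ and $\alpha!=\int_0^\infty y^\alpha e^{-y}dy$. Given a positive $w\in C(\Gamma)$, let $w_-$ and $w_+$ be the minimum and the maximum of the geometric means
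$$\exp\left(\frac1{2\pi}\int_\gamma\log w\,ds\right)$$
over all great circles $\gamma\subset\Gamma$.

\begin{Theorem}
Under the assumptions of Theorem 1.1, let $v$ be the boundary profile, $w=|v|$, and
$$a(k,\nu)=-ie^{i\pi\nu+2\psi(k,\nu)}\,{\rm sgn}(v)\,\alpha!\,(2\rho(k,\nu))^{-\alpha-2}.$$
For all $\varepsilon,\delta>0$ there is $C>0$ with the following property. If $-ik$ is a resonance with $|k|\ge C$ and $|\arg k|\le\frac\pi2-\varepsilon$, then $|1+y\,a(k,\nu)|\le\delta$ for some $\nu\in{\cal L}$ and some $y\in[w_-,w_+]$.
\end{Theorem}

\noindent
{\bf Remark 3.} Thus, away from the real axis, the resonances cluster near arcs determined by the Radon transform of $\log|v|$. It is essential for the proof that these sets are arcs rather than two-dimensional regions, and this comes from $v$ being real. Recall that complex potentials may have no resonances at all \cite{C3}. We do not treat supports other than balls, profiles with zeros, or non-constant jumps of $n$, and we obtain no remainder estimate in (1.4).

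\medskip
Our starting point is the method by which Vodev \cite{V2} located the interior transmission eigenvalues. At complex frequencies the solutions of the Dirichlet problem are boundary layers. The difference of the Dirichlet-to-Neumann maps of two media can therefore be approximated by an explicit elliptic operator on $\Gamma$, and one is left with inverting an operator on the boundary. In Section 3 we apply this to the perturbed and the free medium in $B$. It puts the scattering determinant in the form $\det(1+a(k,\Lambda)M)$, where $\Lambda$ is a square root of the shifted Laplacian on $\Gamma$ and $M$ is close to multiplication by $w$.

Here the last step of \cite{V2}, inversion of the principal symbol, is not available. The function $a$ grows exponentially and changes by a fixed factor from one eigenvalue of $\Lambda$ to the next, while $w$ couples neighbouring eigenspaces. We invert the resulting model operator in Section 2. The argument combines Weinstein's averaging on the sphere \cite{W} with an operator version of the scalar Wiener--Hopf factorization. In Section 4 this yields a lower bound for the determinant which matches the upper bound. In Section 5 we pass from these bounds to the counting function by subharmonicity, an approach familiar from \cite{C4}, \cite{DV}, \cite{Sj}.

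\section{A model operator on the sphere}

Let $\Lambda=(-\Delta_\Gamma+(d-2)^2/4)^{1/2}$. Its spectrum is ${\cal L}$, and the eigenprojection $\Pi_\nu$ has rank
\begin{equation}
d_\nu=\frac{2\nu^{d-2}}{(d-2)!}+O(\nu^{d-3}).\tag{2.1}
\end{equation}
We put $\Pi_\nu=0$ for $\nu\notin{\cal L}$, and identify functions on $\Gamma$ with multiplication operators on $L^2(\Gamma)$. If $f$ is the restriction of a polynomial of degree $m_0$, then $\Pi_{\nu'}f\Pi_\nu=0$ for $|\nu-\nu'|>m_0$. Given $\kappa\in{\bf C}$ with $\Re\kappa>0$ and $\nu_0\in{\cal L}$, set
$$E=e^{\kappa(\Lambda-\nu_0)},\qquad \Pi_\le=\sum_{\nu\le\nu_0}\Pi_\nu,\qquad\Pi_>=1-\Pi_\le .$$
The domain $D(E)$ does not depend on $\nu_0$.

\begin{prop}
Let $w\in C(\Gamma)$ be positive and let $t\in{\bf C}\setminus\{0\}$ satisfy
\begin{equation}
-te^{\kappa j}\notin[w_-,w_+],\quad\forall j\in{\bf Z}.\tag{2.2}
\end{equation}
Then for all large $\nu_0$ the operator $tE+w:D(E)\to L^2(\Gamma)$ is bijective, and the norm of its inverse on $L^2(\Gamma)$ is bounded independently of $\nu_0$.
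\end{prop}

{\it Proof.} Put $f=\log w$ and $\delta=\inf_j{\rm dist}(-te^{\kappa j},[w_-,w_+])$. Since $|te^{\kappa j}|$ tends to $0$ or $\infty$ as $j\to\pm\infty$, we have $\delta>0$. Suppose first that $f$ is the restriction of a real polynomial. We will prove bijectivity for large $\nu_0$ together with
\begin{equation}
\limsup_{\nu_0\to\infty}\|(tE+w)^{-1}\|\le\delta^{-1}\exp\left(C_\kappa\|f\|_\infty\right),\tag{2.3}
\end{equation}
where $C_\kappa$ depends only on $\kappa$. For $m\in{\bf Z}$ let
$$F_m=\sum_\nu\Pi_{\nu+m}f\Pi_\nu=\frac1{2\pi}\int_0^{2\pi}e^{-ims}e^{is\Lambda}fe^{-is\Lambda}ds.$$
Only finitely many $F_m$ are non-zero, their sum is $f$, and
$$\|F_m\|\le\|f\|_\infty,\qquad F_m^*=F_{-m}.$$
By Egorov's theorem each $F_m$ is a classical pseudo-differential operator of order zero, and the principal symbol of $F_0$ is the mean of $f$ along the great circles (see \cite{W} or Section 29.2 of \cite{Ho}). Hence the $F_m$ commute modulo compact operators, and the essential spectrum of $F_0$ lies in $[\log w_-,\log w_+]$.

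Set $g_m=(e^{\kappa m}-1)^{-1}$ for $m\neq0$, and
$$G=\sum_{m\neq0}g_mF_m,\qquad G'=\sum_{m\neq0}e^{\kappa m}g_mF_m.$$
Then
\begin{equation}
G'-G=f-F_0.\tag{2.4}
\end{equation}
Each $F_m$ is bounded on $D(E)$ with the graph norm, and $EF_m=e^{\kappa m}F_mE$ there. Therefore $EG=G'E$. Summing the exponential series, we see that $e^{\pm G}$ preserve $D(E)$ and
\begin{equation}
Ee^{\pm G}=e^{\pm G'}E.\tag{2.5}
\end{equation}
Since $g_{-m}=-1-g_m$, we can write
$$G=-\sum_{m>0}F_{-m}+\sum_{m>0}g_m(F_m-F_{-m}).$$
The self-adjoint part of $\sum_{m>0}F_{-m}$ equals $(f-F_0)/2$, and $\sum_{m>0}|g_m|<\infty$. So the self-adjoint part of $G$ has norm at most $C_\kappa\|f\|_\infty$, whatever the degree of $f$. By (2.4) the same is true of $G'$. As $\|e^X\|\le e^{\|(X+X^*)/2\|}$ for every bounded operator $X$, we get
\begin{equation}
\|e^{\pm G}\|,\ \|e^{\pm G'}\|\le\exp\left(C_\kappa\|f\|_\infty\right).\tag{2.6}
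\end{equation}

Let $Y=e^{-G'}we^G$. This operator is invertible and independent of $\nu_0$, and (2.5) gives
\begin{equation}
tE+w=e^{G'}(tE+Y)e^{-G}.\tag{2.7}
\end{equation}
Modulo compact operators $f$, $G$ and $G'$ commute, so by (2.4) the operator $Y-e^{F_0}$ is compact. Let $\chi:{\bf R}\to[\log w_-,\log w_+]$ be the nearest point map and put $Z=e^{\chi(F_0)}$. Then $Z$ is self-adjoint, commutes with every $\Pi_\nu$, and has spectrum in $[w_-,w_+]$. Since $\chi(x)=x$ on the essential spectrum of $F_0$, the operator $X=Y-Z$ is compact.

On the range of $\Pi_\nu$ the operator $L=tE+Z$ equals $te^{\kappa(\nu-\nu_0)}+Z$. Hence $L:D(E)\to L^2(\Gamma)$ is bijective and $\|L^{-1}\|\le\delta^{-1}$. For fixed $\nu$ we have $E\Pi_\nu\to0$ as $\nu_0\to\infty$, and so $L^{-1}\to Z^{-1}$ strongly. By the compactness of $X$,
$$1+L^{-1}X\longrightarrow1+Z^{-1}X=Z^{-1}Y$$
in norm. The limit is invertible. Thus $tE+Y=L(1+L^{-1}X)$ is bijective for large $\nu_0$, and
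$$\limsup_{\nu_0\to\infty}\|(tE+Y)^{-1}\|\le\delta^{-1}\|Y^{-1}Z\|.$$
Together with (2.6) and (2.7) this proves (2.3).

For a general $f\in C(\Gamma)$ take a real polynomial $\widetilde f$ uniformly close to $f$, and put $\widetilde w=e^{\widetilde f}$. Then $\widetilde w_\pm$ are close to $w_\pm$, so (2.3) holds for $\widetilde w$ with the right-hand side $C_0=2\delta^{-1}\exp(C_\kappa(\|f\|_\infty+1))$. This constant does not depend on the choice of $\widetilde f$. We may therefore arrange that $\|w-\widetilde w\|_\infty\le(4C_0)^{-1}$, and the assertion follows from a Neumann series.
\eproof

\begin{prop}
Under the assumptions of Proposition 2.1, the bounded operator
$$A_0=\Pi_\le(tE+w)+\Pi_>(1+t^{-1}E^{-1}w)$$
is invertible on $L^2(\Gamma)$ for large $\nu_0$, with $\|A_0^{-1}\|$ bounded independently of $\nu_0$.
\end{prop}

{\it Proof.} Let $u\in L^2(\Gamma)$ and $g=A_0u$. Then
$$u-\Pi_>g=\Pi_\le u-t^{-1}E^{-1}\Pi_>wu\in D(E),$$
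and a direct computation gives
$$(tE+w)(u-\Pi_>g)=\Pi_\le g-w\Pi_>g.$$
By Proposition 2.1, $\|u\|\le C\|g\|$. Since $A_0-1$ is compact, $A_0$ is invertible.
\eproof

\section{The Dirichlet-to-Neumann map at complex frequencies}

We write $\lambda=ik$ and let $k$ vary in the sector
$$\Sigma_\varepsilon=\{k\neq0:|\arg k|\le\pi/2-\varepsilon\},\quad\varepsilon>0.$$
In this section and the next, $|k|$ is large unless otherwise stated, and the constants $c,C>0$ may depend on $\varepsilon$. The symbol $o(1)$ stands for a quantity tending to zero as $|k|\to\infty$ in $\Sigma_\varepsilon$. This is meant uniformly in $\nu\in{\cal L}$, and in norm for operators. For all $k\in\Sigma_\varepsilon$ and $\nu\ge0$ we have $|\arg\rho|\le|\arg k|$ and
\begin{equation}
c(\nu+|k|)\le\Re\rho\le|\rho|\le\nu+|k|,\tag{3.1}
\end{equation}
\begin{equation}
\psi(k,0)=k,\quad\partial_k\psi=\frac\rho k,\quad\partial_\nu\psi=\log\frac k{\nu+\rho},\quad\partial_\nu^2\psi=-\frac1\rho.\tag{3.2}
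\end{equation}

\begin{lemma}
The modified Bessel functions satisfy
\begin{equation}
I_\nu(k)=(2\pi\rho)^{-1/2}e^{\psi}(1+o(1)),\qquad K_\nu(k)=\left(\frac\pi{2\rho}\right)^{1/2}e^{-\psi}(1+o(1)).\tag{3.3}
\end{equation}
Moreover, for $0<r\le1$ and $\nu\in{\cal L}$,
\begin{equation}
\left|r^{1/2}I_\nu(kr)/I_\nu(k)\right|\le Ce^{-c|\rho(k,\nu)|(1-r)}.\tag{3.4}
\end{equation}
\end{lemma}

{\it Proof.} As $\nu\to\infty$, the formulas (3.3) hold with relative error $O(\nu^{-1})$, uniformly in all $k\in\Sigma_\varepsilon$, large or not (see Chapter 10, Sections 7 and 8, of \cite{O}). For fixed $\nu$ and $|k|\to\infty$ they are the usual large argument asymptotics, because then $\psi=k+o(1)$. This proves (3.3).

For fixed $\nu$ and $k\to0$, both $I_\nu(k)$ and $e^\psi$ behave like non-zero multiples of $k^\nu$. Hence $|I_\nu(k)|\le C|\rho|^{-1/2}e^{\Re\psi}$ for all $k\in\Sigma_\varepsilon$ and $\nu\in{\cal L}$. By (3.2),
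\begin{equation}
\psi(k,\nu)-\psi(kr,\nu)=\int_r^1\rho(ks,\nu)\frac{ds}s.\tag{3.5}
\end{equation}
By (3.1), the real part of this integral is at least $c(\nu+|k|)(1-r)$, and $|\rho(kr,\nu)|\ge cr|\rho(k,\nu)|$. This gives (3.4).
\eproof

Let ${\cal N}(k)f=\partial_ru|_\Gamma$, where $r=|x|$ and $u$ solves $(P+k^2)u=0$ in $B$, $u|_\Gamma=f$. Let ${\cal N}_0(k)$ be the same map for $-\Delta$. We are interested in the operator
$$T(k)={\cal N}(k)-{\cal N}_0(k).$$
We distinguish three cases. Case I is that of Theorem 1.1, while Cases II and III correspond to (1.6) and (1.7), respectively. In Cases I and II let $v$ be the boundary profile. Since $\Gamma$ is connected, $\varsigma={\rm sgn}(v)$ is constant. Put $p=0$ in Case I, $p=1$ in Case II, and
$$w=|v|,\qquad\sigma=\varsigma\,\alpha!\,k^{2p}(2\rho)^{-\alpha-1},\qquad\mu=\frac\sigma{2\rho}.$$
In Case III put $\rho_1=\sqrt{\nu^2+n_0k^2}$ and
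$$w=1,\qquad\sigma=\rho_1-\rho=\frac{(n_0-1)k^2}{\rho_1+\rho},\qquad\mu=\frac\sigma{\rho_1+\rho}.$$
In all three cases (3.1) implies
\begin{equation}
\big|\log|\mu|\big|\le C\log(|k|+\nu),\qquad|\partial_\nu\mu|+|\partial_k\mu|\le C|\mu|/|k|.\tag{3.6}
\end{equation}

\begin{Theorem}
There is a factorization $\sigma=\sigma_1\sigma_2$, the factors being bounded in $\nu$ for each $k$, such that
\begin{equation}
T(k)=\sigma_1(k,\Lambda)M_0(k)\sigma_2(k,\Lambda),\qquad M_0(k)=w+o(1)\ \text{ on }L^2(\Gamma).\tag{3.7}
\end{equation}
\end{Theorem}

{\it Proof.} Consider first Case III. Choose $h\asymp|k|^{-1}$ so that $z=-h^2k^2$ satisfies $\max\{|\Re z|,|\Im z|\}=1$. Then $z$ stays at a positive distance from $[0,\infty)$. For such $z$, Theorem 3.3 of \cite{V2} reads, in our normalization,
$$\left\|h{\cal N}(k)-{\rm Op}_h\left(\sqrt{r_0-zn_0}+hb\right)\right\|_{L^2(\Gamma)\to H^1_h(\Gamma)}\le Ch.$$
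Here $r_0$ is the principal symbol of $-\Delta_\Gamma$, $H_h^1$ is the semi-classical Sobolev space, and the symbol $b$ does not depend on $n$. We subtract the same estimate for $n\equiv1$. The symbol $\sqrt{r_0-zn_0}-\sqrt{r_0-z}$ is a function of $r_0$ and has order $-1$. By the functional calculus its quantization equals $h\sigma(k,\Lambda)$ modulo $O(h):L^2\to H_h^1$. Thus $hT-h\sigma(k,\Lambda)=O(h):L^2\to H^1_h$. Since $|h\sigma(k,\nu)|\asymp(1+h\nu)^{-1}$, we obtain $\sigma(k,\Lambda)^{-1}T=1+O(h)$. This is (3.7) with $\sigma_1=\sigma$, $\sigma_2=1$.

In Cases I and II the principal symbols of the two maps coincide, and we compute the next term from the boundary layer of the free problem. The equation for $u$ is $(-\Delta+k^2+Q)u=0$, with $Q=V$ or $Q=k^2(n-1)$. We write
$$Q=\varsigma k^{2p}\omega^2q,\qquad\omega=(1-r)^{\alpha/2},$$
where $q\in L^\infty(B)$ has boundary profile $w$ of order zero. Let $R$ be the inverse of $-\Delta+k^2+Q$ with the Dirichlet condition on $\Gamma$. The Dirichlet realization of $P$ in $B$ is self-adjoint and bounded below, so $\|R\|\le C|k|^{-2}$. Let
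$${\cal K}f=\sum_\nu r^{1-d/2}\frac{I_\nu(kr)}{I_\nu(k)}\,\Pi_\nu f$$
be the free Poisson operator. Then $u={\cal K}f-RQ{\cal K}f$, and Green's formula gives $\int_\Gamma(Tf)g=\int_BQu\,{\cal K}g$. In other words,
$$T={\cal K}^t(Q-QRQ){\cal K},$$
the transpose being taken with respect to the bilinear pairings. Set
$$\sigma_2=(\alpha!)^{1/2}(2\rho)^{-(\alpha+1)/2},\qquad\sigma_1=\varsigma k^{2p}\sigma_2,\qquad U=\omega{\cal K}\sigma_2(k,\Lambda)^{-1}.$$
Then $T=\sigma_1M_0\sigma_2$ with
\begin{equation}
M_0=U^tqU-\varsigma k^{2p}U^tq\omega R\omega qU.\tag{3.8}
\end{equation}
We have $Uf=r^{-(d-1)/2}\sum_\nu\Phi_\nu(r)\Pi_\nu f$, where
$$\Phi_\nu(r)=\sigma_2(k,\nu)^{-1}(1-r)^{\alpha/2}r^{1/2}I_\nu(kr)/I_\nu(k).$$
By (3.4),
\begin{equation}
|\Phi_\nu(r)|^2\le C|\rho|^{\alpha+1}(1-r)^\alpha e^{-2c|\rho|(1-r)}.\tag{3.9}
\end{equation}
The orthogonality of the spherical harmonics now yields the following bounds from $L^2(\Gamma)$ to $L^2(B)$, for every fixed $\delta>0$:
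$$\|U\|\le C,\qquad\|\omega U\|^2\le C|k|^{-\alpha},\qquad\|1_{\{r<1-\delta\}}U\|=o(1).$$
The second term in (3.8) is therefore $O(|k|^{2p-2-\alpha})$, which is $o(1)$ in both cases. Extend functions on $\Gamma$ to $B$ so that they are constant along rays. By (1.1) and the last bound, $U^tqU=U^twU+o(1)$.

It remains to show that $U^twU=w+o(1)$. Since $\|U\|\le C$, we may assume for this purpose that $w$ is the restriction to $\Gamma$ of a polynomial, say of degree $m_0$. Then
$$U^twU-w=\sum_{|m|\le m_0}\sum_\nu\left(\int_0^1\Phi_{\nu+m}\Phi_\nu\,dr-1\right)\Pi_{\nu+m}w\Pi_\nu.$$
For fixed $m$ the norm of the inner sum is at most $\|w\|_\infty$ times the supremum of the moduli of its coefficients. So we have to prove that
\begin{equation}
\int_0^1\Phi_{\nu+m}\Phi_\nu\,dr=1+o(1).\tag{3.10}
\end{equation}
It suffices to do this along sequences $(k,\nu)$ with $|k|\to\infty$ on which $\rho/|\rho|$ has a limit $\xi$. We have $\Re\xi>0$ and $\rho(k,\nu+m)/\rho(k,\nu)\to1$. Substitute $r=1-y/|\rho|$. By (3.3) and (3.5), for each $y>0$ the quotient $I_\nu(kr)/I_\nu(k)$ tends to $e^{-\xi y}$, and so does the quotient with index $\nu+m$. By (3.9) and dominated convergence, the integral in (3.10) tends to
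$$\frac{(2\xi)^{\alpha+1}}{\alpha!}\int_0^\infty y^\alpha e^{-2\xi y}dy=1.$$
\eproof

Let $s(\lambda)$ be the determinant of the scattering matrix of $P$. In all three cases we define
\begin{equation}
a(k,\nu)=-ie^{i\pi\nu+2\psi(k,\nu)}\mu(k,\nu),\tag{3.11}
\end{equation}
in agreement with Theorem 1.3.

\begin{prop}
We have
\begin{equation}
s(ik)=\det\left(1+a(k,\Lambda)M(k)\right),\qquad M(k)=w+o(1).\tag{3.12}
\end{equation}
\end{prop}

{\it Proof.} Up to conjugation by $e^{i\pi\Lambda/2}$, which does not change the determinant, the scattering matrix $S(\lambda)$ is described as follows. If $g$ is a finite sum of spherical harmonics, there is a solution $u\in H^2_{\rm loc}({\bf R}^d)$ of $(P-\lambda^2)u=0$ such that
$$u=r^{1-d/2}\left(2J_\Lambda(\lambda r)g+H^{(1)}_\Lambda(\lambda r)(S(\lambda)-1)g\right),\quad r>1.$$
For real $\lambda$ this is the definition of $S$, since $2J_\nu=H^{(1)}_\nu+H^{(2)}_\nu$. It persists for $\lambda=ik$ by analytic continuation. Recall that
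$$J_\nu(ik)=e^{i\pi\nu/2}I_\nu(k),\qquad H^{(1)}_\nu(ik)=\frac2{\pi i}e^{-i\pi\nu/2}K_\nu(k).$$
Let $f_1$ and $f_2$ be the traces on $\Gamma$ of the two terms of $u$. Their radial derivatives on $\Gamma$ are ${\cal N}_0f_1$ and $({\cal N}_0-W)f_2$, where, by the Wronskian relation and (3.3),
$$W=k\left(\frac{I'_\Lambda(k)}{I_\Lambda(k)}-\frac{K'_\Lambda(k)}{K_\Lambda(k)}\right)=\frac1{I_\Lambda(k)K_\Lambda(k)}=2\rho(k,\Lambda)(1+o(1)).$$
The sum of these derivatives must equal ${\cal N}(f_1+f_2)$. Hence
\begin{equation}
(W+T)f_2=-Tf_1.\tag{3.13}
\end{equation}

Put $\beta=W^{-1}\sigma(k,\Lambda)$. In Cases I and II we have $\beta=\mu(1+o(1))=o(1)$. In Case III the operators $\beta$ and $(1+\beta)^{-1}$ are uniformly bounded, $\beta(1+\beta)^{-1}=\mu(1+o(1))$, and $M_0=1+o(1)$. Thus in all cases $1+\beta M_0$ is invertible and
\begin{equation}
\beta M_0(1+\beta M_0)^{-1}=\mu(k,\Lambda)(w+o(1)).\tag{3.14}
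\end{equation}
By (3.7), the operator $1+W^{-1}T$ is then invertible as well, and (3.13) gives
$$S(ik)-1=-2H^{(1)}_\Lambda(ik)^{-1}W^{-1}\sigma_1M_0(1+\beta M_0)^{-1}\sigma_2J_\Lambda(ik).$$
The operators $H^{(1)}_\Lambda(ik)^{-1}$ and $J_\Lambda(ik)$ are of trace class. Permuting the factors cyclically, we find
$$s(ik)=\det\left(1-\pi ie^{i\pi\Lambda}\frac{I_\Lambda(k)}{K_\Lambda(k)}\,\beta M_0(1+\beta M_0)^{-1}\right).$$
By (3.3), $\pi I_\nu(k)/K_\nu(k)=e^{2\psi}(1+o(1))$. Together with (3.14) this proves (3.12).
\eproof

\section{Estimates for the scattering determinant}

By (3.2) the function $\nu\mapsto\Re\psi(k,\nu)$ is strictly concave. At $\nu=0$ it equals $\Re k>0$ and its derivative vanishes. It therefore has exactly one zero $\nu^*(k)>0$, at which its derivative is negative. The function $\nu^*$ is smooth in $\Re k>0$ and homogeneous of degree one. In particular ${\cal H}$ and $h_d$ are smooth. Set
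\begin{equation}
\kappa(k)=-2(\partial_\nu\psi)(k,\nu^*(k))-i\pi.\tag{4.1}
\end{equation}
This function is continuous and homogeneous of degree zero, and $\Re\kappa(k)>0$.

\begin{lemma}
For every large $k\in\Sigma_\varepsilon$ there is $\nu_0\in{\cal L}$ such that
\begin{equation}
C_1^{-1}\le|a(k,\nu_0)|\le C_1,\tag{4.2}
\end{equation}
with $C_1$ independent of $k$. Any $\nu_0\in{\cal L}$ satisfying (4.2) with a fixed $C_1$ has the following properties:
\begin{equation}
\nu_0=\nu^*(k)+O(\log|k|),\tag{4.3}
\end{equation}
\begin{equation}
\frac1j\log\left|\frac{a(k,\nu_0+j)}{a(k,\nu_0)}\right|\le-c\quad\text{whenever }j\neq0,\ \nu_0+j\in{\cal L},\tag{4.4}
\end{equation}
\begin{equation}
\frac{a(k,\nu_0+j)}{a(k,\nu_0)}=e^{-\kappa(k)j}+o(1)\quad\text{for each fixed }j\in{\bf Z},\tag{4.5}
\end{equation}
\begin{equation}
\sum_{\nu\le\nu_0}d_\nu\log|a(k,\nu)|={\cal H}(k)+O(|k|^{d-1}\log|k|).\tag{4.6}
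\end{equation}
\end{lemma}

{\it Proof.} We have $\log|a|=2\Re\psi+\log|\mu|$. By (3.2) and (3.6), this function is positive at $\nu^*/2$, negative at $2\nu^*$, and has a uniformly bounded $\nu$-derivative in between. This gives (4.2).

By concavity, the slope of the chord of $\Re\psi$ between $\nu^*$ and any other point $\nu\ge0$ is at most $-\Re k/\nu^*\le-c$. Hence (4.2) and (3.6) imply $c|\nu_0-\nu^*|\le C\log(|k|+\nu_0)$, and (4.3) follows. In the same way, the slope between $\nu_0$ and any other point is at most
$$(\Re\psi(k,\nu_0)-\Re k)/\nu_0\le-c.$$
Since $\partial_\nu\log|\mu|=O(|k|^{-1})$, we get (4.4). Formula (4.5) follows from (4.3), (3.6) and the bound $\partial_\nu^2\psi=O(|k|^{-1})$.

Finally, on $0\le\nu\le2\nu^*$ we have $\psi=O(|k|)$, $\partial_\nu\psi=O(1)$ and $\log|\mu|=O(\log|k|)$. So (4.6) follows from (2.1) and (4.3) by comparing the sum with the integral (1.3).
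\eproof

\begin{prop}
For large $k\in\Sigma_\varepsilon$ we have
\begin{equation}
\log|s(ik)|\le{\cal H}(k)+C|k|^{d-1}\log|k|.\tag{4.7}
\end{equation}
Let $k_l\in\Sigma_\varepsilon$ and $\nu_l\in{\cal L}$ be sequences such that
$$|k_l|\to\infty,\qquad\kappa(k_l)\to\kappa,\qquad a(k_l,\nu_l)^{-1}\to t\in{\bf C}\setminus\{0\},$$
and suppose that $\kappa$ and $t$ satisfy (2.2). Then $s(ik_l)\neq0$ for large $l$, and
\begin{equation}
\log|s(ik_l)|={\cal H}(k_l)+O(|k_l|^{d-1}\log|k_l|).\tag{4.8}
\end{equation}
\end{prop}

{\it Proof.} Take $\nu_0$ satisfying (4.2) and write $D=a(k,\Lambda)$. We have
$$1+DM=(\Pi_\le D+\Pi_>)A,\qquad A=\Pi_\le(D^{-1}+M)+\Pi_>(1+DM).$$
By (3.12) and (4.6),
\begin{equation}
\log|s(ik)|={\cal H}(k)+\log|\det A|+O(|k|^{d-1}\log|k|).\tag{4.9}
\end{equation}
By (4.2) and (4.4),
\begin{equation}
|a(k,\nu_0+j)|^{-1}\le Ce^{-c|j|}\ \ (j\le0),\qquad|a(k,\nu_0+j)|\le Ce^{-cj}\ \ (j>0).\tag{4.10}
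\end{equation}
Since $A-1=\Pi_\le(D^{-1}+M-1)+\Pi_>DM$, the trace norm satisfies
$$\|A-1\|_1\le C\sum_{\nu\le\nu_0}d_\nu+C\sum_{j>0}e^{-cj}d_{\nu_0+j}\le C|k|^{d-1}.$$
The inequality $|\det A|\le e^{\|A-1\|_1}$ and (4.9) give (4.7).

Now take $k=k_l$ and $\nu_0=\nu_l$. By (4.5) we have $a(k_l,\nu_l+j)^{-1}\to te^{\kappa j}$ for each $j$. In view of (4.10) this implies
$$\|\Pi_\le(D^{-1}-tE)\|\to0,\qquad\|\Pi_>(D-t^{-1}E^{-1})\|\to0,$$
where $E=e^{\kappa(\Lambda-\nu_l)}$. As $M\to w$, we conclude that $\|A-A_0\|\to0$, with $A_0$ as in Proposition 2.2. By (4.3), $\nu_l\to\infty$. Hence $A$ is invertible for large $l$ and $\|A^{-1}\|\le C$. Consequently,
$$|\det A|^{-1}=\left|\det\left(1-A^{-1}(A-1)\right)\right|\le\exp\left(C|k_l|^{d-1}\right),$$
and (4.8) follows from (4.9).
\eproof

\section{Distribution of the resonances}

We use the following known facts. They hold for our operators, which are black box perturbations of the Laplacian in the sense of \cite{SZ}. Let $\lambda_j$ be the non-zero resonances, repeated according to multiplicity. None of them is real, by Rellich's theorem and unique continuation, and only finitely many lie in $\Im\lambda>0$. By \cite{Z2}, \cite{SZ}, \cite{V1},
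\begin{equation}
N(r)\le Cr^d,\quad r\ge1.\tag{5.1}
\end{equation}
The function $s$ is meromorphic in ${\bf C}$, has modulus one on ${\bf R}$, and
\begin{equation}
s(\lambda)=e^{g(\lambda)}\prod_j\frac{e_d(-\lambda/\lambda_j)}{e_d(\lambda/\lambda_j)},\qquad e_d(z)=(1-z)e^{z+\dots+z^d/d},\tag{5.2}
\end{equation}
where $g$ is a polynomial (see \cite{Z3}, and Chapter 3 of \cite{DZ} for potentials). Thus, with finitely many exceptions, the zeros of $s$ in $\Im\lambda>0$ are the points $-\lambda_j$, and $s$ has finitely many poles there. Finally, a continuous determination of the argument of $s$ on ${\bf R}$ satisfies the Weyl law
\begin{equation}
\frac1{2\pi}\arg s(\lambda)=\tau\lambda^d+o(|\lambda|^d),\quad\lambda\to\pm\infty\tag{5.3}
\end{equation}
(see \cite{C1}, and also \cite{St}). Note that $\tau=0$ in Case I.

\medskip
{\it Proof of Theorem 1.3.} Suppose the assertion is false for some $\varepsilon,\delta>0$. Then there are $k_l\in\Sigma_\varepsilon$, $|k_l|\to\infty$, such that $s(ik_l)=0$ and
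$$|1+y\,a(k_l,\nu)|>\delta,\quad\forall\nu\in{\cal L},\ \forall y\in[w_-,w_+].$$
Choose $\nu_l$ satisfying (4.2). After passing to a subsequence, $\kappa(k_l)\to\kappa$ and $a(k_l,\nu_l)^{-1}\to t\neq0$. By (4.5), $|1+yt^{-1}e^{-\kappa j}|\ge\delta$ for all $j\in{\bf Z}$ and $y\in[w_-,w_+]$. So (2.2) holds, and we have a contradiction with Proposition 4.2.
\eproof

To count the resonances we introduce the functions
$$u_r(\lambda)=r^{-d}\log|s(r\lambda)|,\qquad u_\infty(\lambda)={\cal H}(-i\lambda)=|\lambda|^dh_d(\arg\lambda),\quad\Im\lambda>0.$$

\begin{lemma}
For every $R_0>0$ we have $u_r\to u_\infty$ in $L^1(\{|\lambda|<R_0,\ \Im\lambda>0\})$ as $r\to\infty$.
\end{lemma}

{\it Proof.} We first prove the convergence on compact subsets of $\Im\lambda>0$. On a neighbourhood of such a set $u_r$ is subharmonic for large $r$, and by (4.7),
\begin{equation}
u_r\le u_\infty+O(r^{-1}\log r).\tag{5.4}
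\end{equation}
Fix $\lambda=ik$ with $\Re k>0$, and a sequence $r_l\to\infty$. We claim that, along a subsequence, there are points $z_l\to\lambda$ such that
\begin{equation}
u_{r_l}(z_l)\to u_\infty(\lambda).\tag{5.5}
\end{equation}
Indeed, choose $\nu_l$ satisfying (4.2) at the point $r_lk$, and pass to a subsequence on which $a(r_lk,\nu_l)^{-1}\to t\neq0$. By (3.2), (3.6) and (4.3), for every fixed $\zeta\in{\bf C}$ we have
$$a(r_lk+\zeta,\nu_l)^{-1}\to te^{-b\zeta},\qquad b=\frac{2\rho(k,\nu^*(k))}{k}\neq0.$$
Also $\kappa(r_lk+\zeta)\to\kappa(k)$. The set of $\zeta$ for which one of the numbers $te^{-b\zeta+\kappa(k)j}$, $j\in{\bf Z}$, is real is a countable union of lines. Take $\zeta$ outside this set. Then (2.2) holds with $te^{-b\zeta}$ in place of $t$, and (4.8) gives (5.5) with $z_l=i(k+\zeta/r_l)$.

By (5.4), (5.5) and the compactness theorem for subharmonic functions (Theorem 4.1.9 of \cite{Ho}), every sequence $u_{r_l}$ has a subsequence converging in $L^1_{\rm loc}(\Im\lambda>0)$ to a subharmonic function $u\le u_\infty$. Apply the claim to this subsequence at an arbitrary point $\lambda$. The sub-mean value inequality on discs centered at $z_l$ shows that the mean of $u$ over any small disc centered at $\lambda$ is at least $u_\infty(\lambda)$. Hence $u(\lambda)\ge u_\infty(\lambda)$. Thus $u=u_\infty$, and the whole family $u_r$ converges to $u_\infty$ in $L^1_{\rm loc}(\Im\lambda>0)$.

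To reach the real axis it suffices to show that $u_r$ is bounded in $L^2(\{|\lambda|<R_0\})$ for large $r$. We have $\big|\log|e_d(z)|\big|\le2|z|^{d+1}$ for $|z|\le1/2$. By (5.1), the factors in (5.2) with $|\lambda_j|>2R_0r$ therefore contribute a uniformly bounded function to $u_r$. The remaining factors and $e^g$ contribute
$$r^{-d}\sum_{|\lambda_j|\le2R_0r}\log\left|\frac{\lambda+\lambda_j/r}{\lambda-\lambda_j/r}\right|+\Re q_r(\lambda),$$
where $q_r$ is a polynomial of degree at most $\max\{d,\deg g\}$. By (5.1) the sum is bounded in $L^2(\{|\lambda|<R_0\})$. By the first part of the proof, $u_r$ is bounded in $L^1$ on a small disc contained in the upper half of $\{|\lambda|<R_0\}$, and hence so is $\Re q_r$. These functions lie in a fixed finite-dimensional space of polynomials in $\Re\lambda$, $\Im\lambda$. They are therefore uniformly bounded on $\{|\lambda|<R_0\}$, which completes the proof.
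\eproof

{\it Proof of Theorems 1.1 and 1.2.} Let $\chi\in C_0^\infty({\bf C})$ and write $\lambda=x+iy$. On the real axis $u_r=0$ and, by the Cauchy--Riemann equations, $\partial_yu_r=-r^{-d}\partial_x(\arg s(rx))$. Green's formula in the upper half-plane and (5.2) give
$$r^{-d}\sum_j\chi(-\lambda_j/r)=\frac1{2\pi}\int_{y>0}u_r\Delta\chi\,dxdy-\frac{r^{-d}}{2\pi}\int_{\bf R}\arg s(rx)\,\partial_x\chi(x)\,dx+O(r^{-d}).$$
The last term accounts for the finitely many resonances in $\Im\lambda>0$. By Lemma 5.1 and (5.3),
\begin{equation}
\lim_{r\to\infty}r^{-d}\sum_j\chi(-\lambda_j/r)=\frac1{2\pi}\int_{y>0}u_\infty\Delta\chi\,dxdy+d\tau\int_{\bf R}\chi(x)x^{d-1}dx.\tag{5.6}
\end{equation}

Take first $\chi(\lambda)=\phi(|\lambda|)$, with $\phi$ constant near zero. Since
$$\int_0^\infty R^d(R\phi'(R))'dR=d^2\int_0^\infty\phi(R)R^{d-1}dR,$$
the right-hand side of (5.6) equals
$$(c_d+2\tau)\,d\int_0^\infty\phi(R)R^{d-1}dR.$$
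Approximating the characteristic function of $[0,1]$ from above and from below by such functions $\phi$, we obtain $N(r)=(c_d+2\tau)r^d+o(r^d)$. This is (1.4) in Case I and the first assertion of Theorem 1.2 in Cases II and III.

Next take $\chi$ supported in $\Im\lambda>0$. Then (5.6) says that in the open upper half-plane the measures $r^{-d}\sum_j\delta_{-\lambda_j/r}$ converge weakly to
$$\frac1{2\pi}\Delta u_\infty\,dxdy=\frac1{2\pi}R^{d-1}\left(h_d''(\theta)+d^2h_d(\theta)\right)dR\,d\theta,\qquad\lambda=Re^{i\theta}.$$
The limit has a smooth density, so the masses of the sets $\{\delta\le R\le1,\ \theta_1\le\theta\le\theta_2\}$ converge for every $\delta>0$. By (5.1) the region $R<\delta$ contributes $O(\delta^d)$ as $r\to\infty$. Letting $\delta\to0$, we obtain (1.5).
\eproof

\end{document}
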